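# Local spectral gap in perfect Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a dense subgroup of a connected Lie group $G$, acting on the semisimple quotient of the Lie algebra by matrices with algebraic entries. We prove that the translation action of $\Gamma$ on $G$ has local spectral gap if and only if the Lie algebra is perfect. In particular, we determine the connected Lie groups for which the Banach–Ruziewicz problem has a positive answer.

The passage from the semisimple quotient to $G$ needs no arithmetic. There, a failure of the gap produces an approximate character defined near the identity, and on a perfect group such a character is close to the trivial one.

**Contents.** 1. Introduction. 2. Statement of results. 3. Preliminaries and notation. 4. Approximate characters. 5. Escape from subgroups. 6. Contraction at small scales. 7. Proof of Theorem 1. 8. Proofs of the corollaries. Appendix A. The case of non-perfect groups. Appendix B. Products of small commutators.

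## 1. Introduction

Let $G$ be a connected Lie group with a left Haar measure, and let $\Gamma$ be a countable dense subgroup. It acts on functions by $\gamma f(x)=f(\gamma^{-1}x)$. Fix a non-empty, open, relatively compact set $B\subseteq G$. Following Boutonnet, Ioana and Salehi Golsefidy [BISG], we say that $\Gamma\curvearrowright G$ has *local spectral gap* if there are a finite set $\Omega\subseteq\Gamma$ and $\kappa>0$ such that
$$\|f\|_{L^2(B)}\le\kappa\sum_{\gamma\in\Omega}\|\gamma f-f\|_{L^2(B)}\qquad\text{for all } f\in L^2_{\rm loc}(G)\text{ with }\int_Bf=0 .$$
The choice of $B$ does not matter, and for compact $G$ this is the usual spectral gap.

Let $\mathfrak g$ be the Lie algebra of $G$ and $\mathfrak r$ its solvable radical. We call $G$ *perfect* if $\mathfrak g=[\mathfrak g,\mathfrak g]$. We call $\Gamma$ *algebraic modulo the radical* if it acts on $\mathfrak g/\mathfrak r$, in some basis, by matrices with algebraic entries. Perfectness is necessary for a local spectral gap (Appendix A). Our main result says that for such $\Gamma$ it is the only obstruction.

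**Theorem A.** *Let $\Gamma$ be a countable dense subgroup of a connected Lie group $G$, and assume that $\Gamma$ is algebraic modulo the radical. Then $\Gamma\curvearrowright G$ has local spectral gap if and only if $G$ is perfect.*

The theorem applies, for example, to $\mathrm{SL}_2(\mathbb R)\times\mathrm{SL}_2(\mathbb R)$, to $\mathrm{SL}_n(\mathbb R)\ltimes\mathbb R^n$, to the Poincaré group and to the Jacobi group. We do not remove the algebraicity assumption. Doing so would settle the spectral gap problem for arbitrary dense subgroups of $\mathrm{SU}(2)$. We do show that the assumption plays no role beyond the semisimple quotient.

**Theorem B.** *Let $\Gamma$ be any countable dense subgroup of a connected perfect Lie group $G$. Then $\Gamma\curvearrowright G$ has local spectral gap if and only if the image of $\Gamma$ in the adjoint group of $\mathfrak g/\mathfrak r$ has local spectral gap.*

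The proof of Theorem B has a parallel in the work of Golsefidy, Mallahi-Karai and Mohammadi on spectral independence [GMM]. They consider a random walk on a product of two compact simple groups whose marginals have a gap. If the walk itself has no gap, they extract an approximate homomorphism that is defined only near the identity. They then rule it out by a local form of Ulam stability, in which bounded generation by small commutators is an essential tool.

Our argument concerns an extension, with the quotient in place of the marginals. The partial approximate homomorphisms that arise take values in the circle.

## 2. Statement of results

Write $S$ for the adjoint group of $\mathfrak g/\mathfrak r$ and $p:G\to S$ for the natural surjection. Theorems A and B are contained in the following statement.

**Theorem 1.** *Let $\Gamma$ be a countable dense subgroup of a connected Lie group $G$.*

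1. *If $\Gamma\curvearrowright G$ has local spectral gap, then $G$ is perfect.*
2. *If $G$ is perfect, then $\Gamma\curvearrowright G$ has local spectral gap if and only if $p(\Gamma)\curvearrowright S$ does.*
3. *If $\Gamma$ is algebraic modulo the radical, then $p(\Gamma)\curvearrowright S$ has local spectral gap.*

For compact simple groups, part (3) is due to Bourgain and Gamburd [BG1, BG2] and to Benoist and de Saxcé [BdS]. It was extended to all connected simple Lie groups in [BISG]. Products of two compact simple groups that are not locally isomorphic are covered by [BdS] together with [GMM].

Part (2) was proved by Boutonnet and Ioana [BI] for the group of Euclidean motions. Their proof uses the amenability of that group and estimates of Lindenstrauss and Varjú [LV]. As far as we know, Theorem A was open for non-compact groups other than simple groups and Euclidean motion groups.

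Theorem A is an Archimedean counterpart of the theorem of Salehi Golsefidy and Varjú [GV], in which perfectness characterizes expansion modulo square-free integers. For extensions of finite groups, see [GS]. Local spectral gap has also appeared recently in the work of Machado and Yifrach [MY] on the Stuck–Zimmer conjecture.

We record two consequences. In the first, a *content* is a finitely additive function, with values in $[0,\infty)$, on the relatively compact measurable subsets of $G$.

**Corollary 2.** *Let $G$ be a connected Lie group. Every left-invariant content on $G$ is a multiple of the Haar measure if and only if $G$ is perfect. In that case, invariance under any $\Gamma$ as in Theorem A already forces this conclusion.*

A non-singular action on a probability space $(X,\nu)$ is *strongly ergodic* if $\nu(A_i)(1-\nu(A_i))\to0$ whenever $\nu(\gamma A_i\triangle A_i)\to0$ for all $\gamma$. Let $\mathfrak g^\infty$ denote the last term of the derived series of $\mathfrak g$.

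**Corollary 3.** *Let $\Gamma<G$ be as in Theorem A, and let $H$ be a closed subgroup with Lie algebra $\mathfrak h$. Then $\Gamma\curvearrowright G/H$ is strongly ergodic for the smooth measure class if and only if $\mathfrak g^\infty+\mathfrak h=\mathfrak g$.*

Parts (2) and (3) of Theorem 1 follow, respectively, from the next two theorems.

**Theorem 4.** *Let $G$ be a connected perfect Lie group, $\Gamma$ a countable dense subgroup, and $N$ a closed abelian normal subgroup. If the image of $\Gamma$ in $G/N$ has local spectral gap, then so does $\Gamma\curvearrowright G$.*

**Theorem 5.** *Let $G$ be a connected semisimple Lie group with trivial center. Let $\Gamma$ be a dense subgroup acting on $\mathfrak g$, in some basis, by matrices with algebraic entries. Then for every identity neighborhood $U$ there is a finitely supported probability measure $\mu$ on $\Gamma\cap U$ such that*
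$$\limsup_{i\to\infty}\Bigl(\langle\mu*f_i,f_i\rangle-\tfrac12\|f_i\|_2^2\Bigr)\le0$$
*for every weakly null sequence $(f_i)$ in $L^2(G)$ supported in a fixed compact set.*

### 2.1. Outline of the arguments

**Step 1.** Suppose that Theorem 4 fails. Fourier analysis along $N$ gives almost invariant functions $u_i$ of modulus one that transform under $N$ by characters $\xi_i$.

**Step 2.** If the $\xi_i$ are bounded, the gap on $G/N$ shows that $u_i(xh)/u_i(x)$ is nearly a constant $c_i(h)$ for small $h$. Comparing an almost invariant function with its right translates in this way is a device used by Ioana [Io]. The map $c_i$ is a partial approximate character, so it is close to $1$, and this forces $u_i$ to be nearly constant. A connectedness argument reduces unbounded $\xi_i$ to bounded ones.

**Step 3.** For Theorem 5 we follow the Bourgain–Gamburd method as adapted to non-compact groups in [BISG]. We first construct a measure close to the identity whose powers avoid neighborhoods of all proper connected subgroups. The construction combines Powers' averaging argument [Po] with the use of other places, as in [BrG].

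**Step 4.** The product theorem of He and de Saxcé [HdS] flattens the powers of this measure. A mixing inequality then converts flatness into contraction at every high frequency.

## 3. Preliminaries and notation

### 3.1. Metrics and translations

Let $d=\dim G$. Fix a left-invariant Riemannian metric, and let $B_r$ be the open ball of radius $r$ about $1$. The Haar measure of $E$ is $|E|$, and $\|f\|_K$ is the norm of $f$ in $L^2(K)$. We put
$$\lambda(g)f=gf,\qquad R(h)f(x)=f(xh).$$
Perfect groups are unimodular, so for them both operators are unitary.

There is a constant $C=C(G)$ such that $g^{-1}B_sg\subseteq B_{e^{Cr}s}$ for all $g\in B_r$. Moreover, $B_r$ can be covered by $O_\varepsilon(e^{Cr})$ left translates of $B_\varepsilon$.

We write $\mu^{(n)}$ for the $n$-th convolution power of $\mu$, and $\check\mu$ for its image under inversion. We set $P_\delta=\mathbf 1_{B_\delta}/|B_\delta|$. The least number of $\delta$-balls needed to cover $A$ is $\mathcal N_\delta(A)$.

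### 3.2. Asymptotically invariant sequences

**Definition 1.** A bounded sequence $(f_i)$ in $L^2_{\rm loc}(G)$ is *asymptotically invariant* if $\gamma f_i-f_i\to0$ in $L^2_{\rm loc}$ for every $\gamma\in\Gamma$. It is *trivial* if $f_i-c_i\to0$ in $L^2_{\rm loc}$ for some constants $c_i$.

If $(f_i)$ is asymptotically invariant and $(h_i)$ is bounded in $G$, then $(R(h_i)f_i)$ is asymptotically invariant. The same holds for $(|f_i|)$, and for products of uniformly bounded asymptotically invariant sequences.

**Lemma 6.** *Let $B$ be non-empty, open and relatively compact.*

1. *Suppose that $\gamma f_i-f_i\to0$ in $L^2(B)$ for all $\gamma\in\Gamma$. Then the same holds on every compact set. If in addition $(f_i)$ is bounded, or tends to $0$, in $L^2(B)$, then it is bounded, or tends to $0$, in $L^2_{\rm loc}$.*
2. *$\Gamma\curvearrowright G$ has local spectral gap if and only if every asymptotically invariant sequence is trivial.*
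3. *For an asymptotically invariant sequence, every weak limit point of $(f_i)$ is constant, and every weak limit point of $(|f_i|^2dx)$ is a multiple of the Haar measure.*

*Proof.* A compact set is covered by finitely many sets $\gamma^{-1}B$. We have
$$\|f\|_{\gamma^{-1}B}\le\|f\|_B+\|\gamma f-f\|_B,\qquad \|\gamma'f-f\|_{\gamma^{-1}B}\le\|\gamma\gamma'f-f\|_B+\|\gamma f-f\|_B .$$
This gives (1).

If there is a gap, an asymptotically invariant sequence is asymptotic to constants in $L^2(B)$, hence trivial by (1). If there is none, an enumeration of $\Gamma$ gives functions $f_i$ with $\int_Bf_i=0$ and $\|f_i\|_B=1$ that satisfy the hypothesis of (1). This proves (2).

The limits in (3) are $\Gamma$-invariant, hence $G$-invariant. ∎

### 3.3. Approximate subgroups

We use the following case of [HdS, Theorem 2].

**Theorem 7.** *Let $G$ be a connected semisimple Lie group with trivial center. There is an identity neighborhood $U_0$ such that for every $\kappa>0$ there is $\epsilon>0$ with the following property for all small $\delta$. Suppose that $A\subseteq U_0$ satisfies:*

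1. *$\mathcal N_\delta(A)\le\delta^{-d+\kappa}$;*
2. *$\mathcal N_\rho(\pi(A))\ge\delta^\epsilon\rho^{-\kappa}$ for all $\rho\ge\delta$ and every projection $\pi$ onto a simple factor;*
3. *$A\not\subseteq HB_{\delta^\epsilon}$ for every proper connected Lie subgroup $H$.*

*Then $\mathcal N_\delta(AAA)\ge\delta^{-\epsilon}\mathcal N_\delta(A)$.*

We also need the Balog–Szemerédi–Gowers theorem for metric entropy [Ta, Theorem 6.10], in the following form.

**Lemma 8.** *Let $G$ be as in Theorem 7, and let $A\subseteq B_1$ be a union of $\delta$-balls. Suppose that $\|\mathbf 1_A*\mathbf 1_{A^{-1}}\|_2^2\ge|A|^3/K$ with $K\ge2$. Then there is $A_0\subseteq A$ with*
$$\mathcal N_\delta(A_0)\ge K^{-C}\mathcal N_\delta(A),\qquad \mathcal N_\delta\bigl((A_0^{-1}A_0)^3\bigr)\le K^{C}\mathcal N_\delta(A),$$
*where $C=C(G)$.*

Indeed, the cited theorem gives a $K^{O(1)}$-approximate group $H$ and a point $x$ such that $\mathcal N_\delta(H)$ and $\mathcal N_\delta(A\cap xH)$ are both comparable to $\mathcal N_\delta(A)$, up to powers of $K$. One takes $A_0=A\cap xH$.

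## 4. Approximate characters

In this section we prove Theorem 4. Throughout, $G$ is perfect.

### 4.1. Local stability

The next definition is the scalar case of the partial approximate homomorphisms of [GMM].

**Definition 2.** A map $c:B_\rho\to\mathbb C$ is a *$\rho$-partial $\delta$-approximate character* if $\bigl||c(h)|-1\bigr|\le\delta$ for all $h\in B_\rho$, and $|c(hh')-c(h)c(h')|\le\delta$ whenever $h,h',hh'\in B_\rho$.

**Lemma 9.** *For every $\rho>0$ there is $\rho'>0$ such that every $\rho$-partial $\delta$-approximate character with $\delta\le1/2$ satisfies $|c-1|\le C\delta$ on $B_{\rho'}$. The constant $C$ depends only on $d$.*

*Proof.* By Lemma 21, there is a ball $B_{\rho'}$ consisting of products of $d$ commutators of elements of $B_{\rho/4d}$. Such a product is a word of length $4d$ all of whose prefixes lie in $B_\rho$. Now expand $c$ along the word, using $c(1)=1+O(\delta)$ and $c(h)c(h^{-1})=1+O(\delta)$. ∎

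**Proposition 10.** *Let $(u_i)$ be asymptotically invariant with $|u_i|=1$. Suppose that $\bigl((R(h_i)u_i)\,\overline{u_i}\bigr)$ is trivial for every sequence $h_i\to1$. Then $(u_i)$ is trivial.*

*Proof.* Let $c_i(h)$ be the mean of $(R(h)u_i)\overline{u_i}$ over $B_2$, and let $\delta>0$ be small. There are $\rho\le1$ and $i_0$ such that
$$\|R(h)u_i-c_i(h)u_i\|_{B_2}\le\delta\qquad(h\in B_\rho,\ i\ge i_0).$$
Otherwise we could build a sequence $h_i\to1$ violating the hypothesis.

Since $R(hh')=R(h)R(h')$, it follows that
$$\|R(hh')u_i-c_i(h)c_i(h')u_i\|_{B_1}\le2\delta\qquad(h,h'\in B_\rho).$$
As $|u_i|=1$, the map $c_i$ is a $\rho$-partial $O(\delta)$-approximate character. Lemma 9 now gives $\|R(h)u_i-u_i\|_{B_1}=O(\delta)$ for all $h\in B_{\rho'}$ and $i\ge i_0$.

Since $\delta$ was arbitrary, the Fréchet–Kolmogorov criterion shows that $(u_i)$ is relatively compact in $L^2(B_{1/2})$. Its limit points are constant by Lemma 6(3). Hence it is trivial by Lemma 6(1). ∎

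### 4.2. Functions that transform by a character

For the rest of the section, $N$ and $\Gamma$ are as in Theorem 4, and the action on $G/N$ has local spectral gap.

The group $G$ acts continuously on the dual group $\widehat N$ by $(h\xi)(n)=\xi(h^{-1}nh)$. We say that $f$ has *type* $\xi$ if $f(xn)=\xi(n)f(x)$ for all $x\in G$ and $n\in N$. In that case $R(h)f$ has type $h\xi$.

**Lemma 11.** *Let $(f_i)$ be asymptotically invariant.*

1. *Suppose that $\xi_i\in\widehat N$ and $\int_M\|R(n)f_i-\xi_i(n)f_i\|_K^2\,dn\to0$ for all compact $M\subseteq N$ and $K\subseteq G$. Then there are functions $f_i'$ of type $\xi_i$ with $f_i-f_i'\to0$ in $L^2_{\rm loc}$.*
2. *If $R(m_i)f_i-f_i\to0$ in $L^2_{\rm loc}$ for every bounded sequence $(m_i)$ in $N$, then $(f_i)$ is trivial.*

*Proof.* Let $\varphi\ge0$ be a Bruhat function. Thus $\varphi$ is continuous, $\int_N\varphi(xn)\,dn=1$ for all $x$, and $\operatorname{supp}\varphi\cap KN$ is compact for every compact $K$. Put
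$$f_i'(x)=\int_N\varphi(xn)f_i(xn)\overline{\xi_i(n)}\,dn .$$
This function has type $\xi_i$. For $x\in K$, only $n$ in a fixed compact set contribute to the integral. So (1) follows from the Cauchy–Schwarz inequality.

In (2), the hypothesis of (1) holds with $\xi_i=1$. The functions $f_i'$ descend to an asymptotically invariant sequence on $G/N$, which is trivial by Lemma 6(2). ∎

**Lemma 12.** *Let $(u_i)$ be asymptotically invariant, with $|u_i|=1$ and $u_i$ of type $\xi_i$. Then $(u_i)$ is trivial and $\xi_i\to1$.*

*Proof.* Let $h_i\to1$. The functions $(R(h_i)u_i)\overline{u_i}$ have modulus one, form an asymptotically invariant sequence, and have types $(h_i\xi_i)\xi_i^{-1}$.

Suppose first that
$$(h_i\xi_i)\,\xi_i^{-1}\to1\quad\text{for every sequence }h_i\to1. \tag{1}$$
By Lemma 11(2), the hypothesis of Proposition 10 holds, so $(u_i)$ is trivial. Since $R(n)u_i-u_i=(\xi_i(n)-1)u_i$, it follows that $\xi_i\to1$ uniformly on compact sets.

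By continuity of the action, (1) holds whenever $(\xi_i)$ is relatively compact in $\widehat N$. The lemma is therefore proved in that case.

It remains to show that (1) always holds. If it fails, then after passing to a subsequence there are $h_i\to1$ and a compact identity neighborhood $W\subseteq\widehat N$ with $(h_i\xi_i)\xi_i^{-1}\notin W$. On a minimizing geodesic from $1$ to $h_i$, choose a point $h_i'$ with $(h_i'\xi_i)\xi_i^{-1}\in\partial W$.

The sequence $(R(h_i')u_i)\overline{u_i}$ satisfies the hypotheses of the lemma. Its types lie in the compact set $\partial W$, which does not contain $1$. This contradicts the relatively compact case. ∎

*Proof of Theorem 4.* Suppose that $(f_i)$ is asymptotically invariant and not trivial. By Lemma 11(2), there is a bounded sequence $(m_i)$ in $N$ such that $g_i=R(m_i)f_i-f_i$ does not tend to $0$. By Lemma 6(3), after passing to a subsequence and rescaling, we may assume that
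$$|f_i|^2dx\to dx,\qquad |g_i|^2dx\to a\,dx\quad\text{weakly},\qquad a>0 .$$

For $\psi\in C_c(N)$ and $\xi\in\widehat N$, put
$$T^\psi_\xi f(x)=\int_Nf(xn)\psi(n)\overline{\xi(n)}\,dn .$$
This operator commutes with left translations. Since $N$ is abelian, it also commutes with $R(m)$ for $m\in N$. Writing $\psi_m(n)=\psi(m^{-1}n)$, we have
$$(R(m)-\xi(m))\,T_\xi^\psi f=\xi(m)\,T_\xi^{\psi_m-\psi}f. \tag{2}$$
Plancherel's theorem gives
$$\int_{\widehat N}\|T^\psi_\xi f\|_K^2\,d\xi=\int_N|\psi(n)|^2\,\|f\|^2_{Kn}\,dn. \tag{3}$$
Let $K$ be a ball. As $i\to\infty$, the right side of (3) tends to $|K|\|\psi\|_2^2$ for $f=f_i$, and to $a|K|\|\psi\|_2^2$ for $f=g_i$. It tends to $0$ for $f=\gamma f_i-f_i$.

Exhaust $\Gamma$ by finite sets $\Omega_j$ and $N$ by compact sets $M_j$. Define
$$E_j(F,\xi)=\sum_{\gamma\in\Omega_j}\|\gamma F-F\|_{B_j}^2+\int_{M_j}\|R(m)F-\xi(m)F\|^2_{B_j}\,dm .$$
Since $N$ is amenable, for each $j$ we can choose $\psi$ with $\|\psi\|_2=1$ and
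$$j\,|B_j|\int_{M_j}\|\psi_m-\psi\|_2^2\,dm<\tfrac a2|B_1| .$$
By (2) and (3), for some large $i=i(j)$,
$$\int_{\widehat N}\Bigl(\|T_\xi^\psi g_i\|_{B_1}^2-\tfrac a2\|T^\psi_\xi f_i\|^2_{B_1}-j\,E_j(T^\psi_\xi f_i,\xi)\Bigr)d\xi>0 .$$
Choose $\xi_j$ at which the integrand is positive. A suitable multiple $F_j$ of $T^\psi_{\xi_j}f_{i(j)}$ then satisfies
$$\|R(m_{i(j)})F_j-F_j\|_{B_1}=1,\qquad\|F_j\|_{B_1}^2\le2/a,\qquad E_j(F_j,\xi_j)\le1/j .$$

The sequence $(F_j)$ is asymptotically invariant by Lemma 6(1), and it has no trivial subsequence. By Lemma 11(1), we may modify it by a sequence tending to $0$ so that $F_j$ has type $\xi_j$.

Then $|F_j|$ is $N$-invariant, so $(|F_j|)$ is trivial by Lemma 11(2). Along a subsequence, $|F_j|\to c$ in $L^2_{\rm loc}$. We have $c>0$, because $(F_j)$ has no trivial subsequence.

Put $u_j=F_j/|F_j|$. On the $N$-invariant set where $F_j=0$, define $u_j$ to be any measurable function of modulus one and type $\xi_j$. Then $F_j-cu_j\to0$, so $(u_j)$ is asymptotically invariant and not trivial. This contradicts Lemma 12. ∎

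## 5. Escape from subgroups

In this section and the next, $G$ and $\Gamma$ are as in Theorem 5. By [BrG, Theorem 2.1], finitely many elements sufficiently close to $1$ generate a dense subgroup of $G$ as soon as their logarithms generate $\mathfrak g$. We may therefore assume that $\Gamma$ is finitely generated.

The goal of this section is the following proposition. It is important that $c$ does not depend on $k$.

**Proposition 13.** *There is $c>0$ with the following property. For every $0<\varepsilon<1$ and every sufficiently large integer $k$, there is a finitely supported symmetric probability measure $\mu$ on $\Gamma\cap B_\varepsilon$ such that $\lambda(\mu)\ge0$ and*
$$\mu^{(n)}(gHB_\rho)\le C_\mu\,\rho^{\,c}$$
*for all $0<\rho\le1$, all $n\ge k^{-1}\log(1/\rho)$, all $g\in G$, and all proper connected Lie subgroups $H$.*

The Zariski closure of $\Gamma$ is connected and semisimple. The set $\Gamma\cap U$ is Zariski dense in it for every identity neighborhood $U$.

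Decompose the exterior powers of $\mathfrak g$ into irreducible $\Gamma$-modules over $\overline{\mathbb Q}$, and let $\mathcal V$ be the finite list of non-trivial summands. For $V\in\mathcal V$, let $\mathbb P(V)$ be the set of lines of $V$ over $\overline{\mathbb Q}$. There are a number field $F$ and an integer $q\geq 1$ such that $\Gamma$ acts on each $V$ by matrices of determinant one over $\mathcal O_F[1/q]$.

**Lemma 14.** *Every proper connected Lie subgroup $H$ preserves a line in $V\otimes\mathbb C$ for some $V\in\mathcal V$.*

*Proof.* If $\mathfrak h$ is not an ideal, the line $\wedge^{\dim\mathfrak h}\mathfrak h$ is preserved by $H$ but not by $G$. It therefore has a non-zero projection to some non-trivial summand, and this projection is $H$-invariant.

If $\mathfrak h$ is an ideal, then $H$ fixes a non-zero vector in a complementary ideal. A non-zero component of this vector spans the required line. ∎

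**Lemma 15.** *For every $\theta>0$ there is a finitely supported symmetric probability measure $\mu_0$ on $\Gamma\cap B_1$ that acts with norm at most $\theta$ on $\ell^2(\mathbb P(V))$ for every $V\in\mathcal V$.*

*Proof.* Let $U=B_{1/(6|\mathcal V|)}$. It suffices to find, for each $V$, a probability measure $\sigma_V$ on $\Gamma\cap U^3$ of norm at most $\min(\theta,1)$ on $\ell^2(\mathbb P(V))$. Indeed, if $\sigma$ is the convolution of all the $\sigma_V$, then $\mu_0=\check\sigma*\sigma$ is as required.

Let $D=\dim V$. The image of $\Gamma\cap U$ in $\mathrm{SL}_D(\mathcal O_F[1/q])$ is infinite, so it is unbounded at some place $v$ of $F$. Choose $\gamma_t\in\Gamma\cap U$ with $\|\gamma_t\|_v\to\infty$, and divide each $\gamma_t$ by its largest entry. Along a subsequence, the resulting matrices converge to a non-zero singular matrix $\pi$ over $F_v$. Its image $I$ and its kernel $J$ are proper subspaces.

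For any $M$ we can choose $a_1,\dots,a_M\in\Gamma\cap U$ so that any $D$ of the subspaces $a_iI$ have zero intersection. To see this, note that for a subspace $W\ne0$ the condition $W\not\subseteq aI$ is Zariski open in $a$, and it is non-empty by irreducibility. We may thus choose each $a_i$ so that $a_iI$ contains no non-zero intersection of earlier subspaces, the empty intersection included. In the same way, choose $b_1,\dots,b_M\in\Gamma\cap U$ so that any $D$ of the subspaces $b_i^{-1}J$ have zero intersection.

Extend $v$ to $\overline{\mathbb Q}$. Let $X_i$ and $Y_i$ be the sets of lines within $v$-adic distance $\eta$ of $a_iI$ and of $b_i^{-1}J$, respectively. If $\eta$ is small, each line lies in fewer than $D$ of the $X_i$ and in fewer than $D$ of the $Y_i$.

For large $t$, the element $g_i=a_i\gamma_tb_i$ maps the complement of $Y_i$ into $X_i$. Hence, as operators on $\ell^2(\mathbb P(V))$,
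$$\sum_ig_i=\sum_ig_i\mathbf 1_{Y_i}+\sum_i\mathbf 1_{X_i}\,g_i\,(1-\mathbf 1_{Y_i}).$$
By the Cauchy–Schwarz inequality, each sum on the right has norm at most $\sqrt{MD}$. So the average of the point masses at the $g_i$ has norm at most $2\sqrt{D/M}$, and we take $M$ large. ∎

**Lemma 16.** *Let $\Sigma\subseteq\Gamma$ be finite. There is $C_1\ge1$ with the following properties for all $L\ge1$ and $V\in\mathcal V$.*

1. *Words of length at most $L$ in $\Sigma$ have norm at most $e^{C_1L}$ on $V\otimes\mathbb C$.*
2. *Let $\Omega$ be a set of such words. If a unit vector $x\in V\otimes\mathbb C$ satisfies $|wx\wedge x|\le e^{-C_1L}$ for all $w\in\Omega$, then $\Omega$ fixes a point of $\mathbb P(V)$.*

*Proof.* Part (1) is clear. For (2), consider the coordinates of $wx\wedge x$, for $w\in\Omega$, as quadratic forms in $D=\dim V$ variables. Their coefficients lie in $F$. They have a common denominator of size $e^{O(L)}$, and all their conjugates have size $e^{O(L)}$.

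Suppose that the forms have no common zero in $\mathbb P(V)$. By Macaulay's bound, they generate an ideal containing all forms of degree $D+1$. Choose a basis of the space of forms of degree $D+1$ consisting of products of a monomial with one of our quadratic forms.

The determinant of this basis is a non-zero element of $F$, with denominator and conjugates of size $e^{O(L)}$. So its absolute value is at least $e^{-O(L)}$. By Cramer's rule, each $x_j^{D+1}$ is a combination of the basis elements with coefficients of size $e^{O(L)}$. Thus at every unit vector one of the quadratic forms has absolute value at least $e^{-O(L)}$. ∎

*Proof of Proposition 13.* Let $C=C(G)$ be as in §3.1. Take $\mu_0$ from Lemma 15 with $\theta=e^{-C-1}$, and let $C_1$ be given by Lemma 16 for $\Sigma=\operatorname{supp}\mu_0$. Put $c=1/(10C_1)$.

The measure $\mu_0^{(k)}$ is supported in $B_k$. So some left translate of $B_{\varepsilon/2}$ has $\mu_0^{(k)}$-mass $\gg_\varepsilon e^{-Ck}$. Let $\sigma$ be the normalized restriction of $\mu_0^{(k)}$ to this translate, and put $\mu=\check\sigma*\sigma$.

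Then $\lambda(\mu)\ge0$, and $\mu$ is supported on words of length at most $2k$ that lie in $B_\varepsilon$. Since $\sigma\ll_\varepsilon e^{Ck}\mu_0^{(k)}$ pointwise, $\mu$ has norm $O_\varepsilon(e^{-2k})$ on each $\ell^2(\mathbb P(V))$. For large $k$ this is at most $e^{-k}$, and therefore
$$\mu^{(n)}(\operatorname{Stab}\ell)\le e^{-kn}\qquad\text{for all }\ell\in\mathbb P(V). \tag{4}$$

We may assume that $\rho$ is small, since the remaining range is absorbed by $C_\mu$. Put
$$n_0=\lfloor c\,k^{-1}\log(1/\rho)\rfloor,\qquad L=4kn_0,$$
so that $e^{C_1L}\le\rho^{-2/5}$. Let $E=gHB_\rho\cap\operatorname{supp}\mu^{(n_0)}$, and let $x$ be a unit vector spanning an $H$-invariant line, as in Lemma 14.

Every $w\in E^{-1}E$ has length at most $L$ and lies in $B_\rho HB_\rho$. Hence
$$|wx\wedge x|\ll\rho\,\|w\|\le\rho^{3/5}.$$
For small $\rho$, this gives $|wx\wedge x|\le e^{-C_1L}$. By Lemma 16, the set $E^{-1}E$ fixes a point of $\mathbb P(V)$. By (4),
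$$\mu^{(n_0)}(E)^2\le\mu^{(2n_0)}(E^{-1}E)\le e^{-2kn_0}.$$
Thus $\mu^{(n_0)}(gHB_\rho)\le e^k\rho^c$. This bound is uniform in $g$, so it persists for all $n\ge n_0$. ∎

## 6. Contraction at small scales

We now prove Theorem 5.

### 6.1. Flattening

**Lemma 17.** *For all $c,\alpha>0$ there is $\tau>0$ such that the following holds for small $\delta$. Let $\nu$ be a symmetric probability measure supported in $B_{\tau\log(1/\delta)}$. Suppose that $\|\nu*P_\delta\|_2\ge\delta^{-\alpha}$, and that*
$$\nu(gHB_\rho)\le\delta^{-\tau}\rho^c \tag{5}$$
*for all $\rho\ge\delta$, all $g\in G$, and all proper connected Lie subgroups $H$. Then*
$$\|\nu*\nu*P_\delta\|_2\le\delta^\tau\|\nu*P_\delta\|_2 .$$

*Proof.* Write $X\lesssim Y$ for $X\le\delta^{-C\tau}Y$, where $C$ depends only on $G$. Put $\phi=\nu*P_\delta$, and suppose that the conclusion fails.

There is $\delta'$ with $2\delta\le\delta'\lesssim\delta$ such that $y^{-1}B_{2\delta}y\subseteq B_{\delta'/2}$ for all $y\in\operatorname{supp}\nu$. Then $yB_\delta\subseteq byB_{\delta'}$ for every $b\in B_{2\delta}$. Averaging over $b$ with respect to $P_\delta*P_\delta$ gives the pointwise bound
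$$\nu*\nu*P_\delta\lesssim\phi*\check\phi*P_{\delta'}.$$
Hence $\|\phi*\check\phi\|_2\gtrsim\|\phi\|_2$.

Let $Z$ be a maximal $\delta$-separated subset of $G$, and put $w(z)=\nu(zB_{2\delta})/|B_\delta|$ for $z\in Z$. Then $\phi\le w(z)$ on $zB_\delta$. By bounded overlap,
$$|B_\delta|\sum_z w(z)\ll1,\qquad |B_\delta|\sum_z w(z)^2\ll\|\phi\|_2^2 .$$
The balls with $w(z)\le1$ contribute to $\phi$ a function whose $L^1$ and $L^2$ norms are $\lesssim1$. By Young's inequality, this contribution may be discarded when $\tau$ is small in terms of $\alpha$.

Sort the remaining points $z$ according to the dyadic size of $w(z)$, and according to their position in a cover by balls of a small fixed radius. The number of classes is $\lesssim1$. Each class gives a function $\psi=w\mathbf 1_A$, where $A$ is the union of its balls $zB_\delta$ and $w/2<w(z)\le w$ on the class. We have $\|\psi\|_1\ll1$ and $\|\psi\|_2\ll\|\phi\|_2$.

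Since $G$ is unimodular, the Cauchy–Schwarz inequality gives
$$\|\psi_1*\check\psi_2\|_2^2\le\|\psi_1*\check\psi_1\|_2\,\|\psi_2*\check\psi_2\|_2 .$$
So a single class satisfies $\|\psi*\check\psi\|_2\gtrsim\|\phi\|_2$. By Young's inequality, $\|\psi\|_1\gtrsim1$ and $\|\psi\|_2\gtrsim\|\phi\|_2$. It follows that
$$w|A|\gtrsim1,\qquad|A|\lesssim\delta^{2\alpha},\qquad\|\mathbf 1_A*\mathbf 1_{A^{-1}}\|_2^2\gtrsim|A|^3 .$$

Translate $A$ and $\nu$ on the left so that $A\subseteq B_1$ and $A^{-1}A\subseteq U_0$. This preserves (5) and the estimates just displayed. Let $A_0$ be given by Lemma 8, and put $A'=A_0^{-1}A_0$. Then
$$\mathcal N_\delta(A'A'A')\lesssim\mathcal N_\delta(A)\lesssim\mathcal N_\delta(A'),\qquad\mathcal N_\delta(A')\lesssim\delta^{-d+2\alpha}. \tag{6}$$
The set $A_0$ meets $\gtrsim\mathcal N_\delta(A)$ of the balls that make up $A$. Therefore
$$\nu(A_0B_{3\delta})\gtrsim w|A|\gtrsim1. \tag{7}$$

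We check the hypotheses of Theorem 7 for $A'$, with $\kappa=\min(c,\alpha)$ and the corresponding $\epsilon$. We take $\tau$ small in terms of $c$, $\alpha$ and $\epsilon$.

The first hypothesis follows from (6).

For the second, let $\pi$ be the projection onto a simple factor, and let $H=\ker\pi$. The set $A_0B_{3\delta}$ is covered by $\mathcal N_\rho(\pi(A_0))$ sets of the form $gHB_{C\rho}$. So (5) and (7) give $\mathcal N_\rho(\pi(A_0))\gtrsim\rho^{-c}$ for $\delta\le\rho\le1$. The same bound holds for $A'$, which contains a left translate of $A_0$.

For the third, suppose that $A'\subseteq HB_{\delta^\epsilon}$. Then $A_0B_{3\delta}\subseteq aHB_{4\delta^\epsilon}$ for any $a\in A_0$. By (5) and (7), this gives $1\lesssim\delta^{c\epsilon}$, which is false.

Theorem 7 now contradicts (6). ∎

**Corollary 18.** *Let $\alpha>0$. There is an integer $J$, depending only on $G$, $\alpha$ and the constant $c$ of Proposition 13, with the following property. If $k$ is large and $\mu$ is given by that proposition, then for all small $\delta$,*
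$$\|\mu^{(n)}*P_\delta\|_2\le\delta^{-\alpha},\qquad\text{where } n=2^J\lceil k^{-1}\log(1/\delta)\rceil .$$

*Proof.* Let $\tau$ be given by Lemma 17, put $J=\lceil d/\tau\rceil$, and take $k\ge2^{J+1}/\tau$. Let $n_0=\lceil k^{-1}\log(1/\delta)\rceil$.

For $j\le J$ and small $\delta$, the measure $\mu^{(2^jn_0)}$ is supported in $B_{\tau\log(1/\delta)}$. It satisfies (5) by Proposition 13. The norms $\|\mu^{(2^jn_0)}*P_\delta\|_2$ are non-increasing in $j$, and the first is $O(\delta^{-d/2})$. By Lemma 17, they drop by a factor $\delta^\tau$ at each step as long as they are at least $\delta^{-\alpha}$. ∎

### 6.2. A mixing inequality

Let $\Delta\ge0$ be the Laplacian of the left-invariant metric. It commutes with $\lambda(G)$. The next lemma plays the role of the mixing inequality of [BISG].

**Lemma 19.** *Let $K\subseteq G$ be compact. For all $f,f'\in L^2(G)$ supported in $K$ and all small $r$,*
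$$\Bigl(\int_G|\langle\lambda(g)f',f\rangle|^2dg\Bigr)^{1/2}\ll_K\|f'\|_2\Bigl(r^{1/4}\|f\|_2+r^{-d-2}\|(1+\Delta)^{-1}f\|_2\Bigr).$$

*Proof.* The integrand vanishes outside $K'=KK^{-1}$.

Write $\mathfrak g=\mathfrak e_1\oplus\dots\oplus\mathfrak e_s$ as a vector space, where each $\mathfrak e_j$ is of one of two kinds:

- a compact simple ideal;
- a line $\mathbb RX$, where $[Y,X]=X$ for some $Y\in\mathfrak g$.

This is possible. In a non-compact simple ideal, the vectors $X$ of the second kind include the restricted root vectors and form an $\mathrm{Ad}$-invariant set, so they span the ideal.

Let $m_j$ be the image under $\exp$ of a smooth probability density on $\mathfrak e_j$, rescaled to have support of size $r$. Then
$$f=\sum_j(1-\lambda(m_j))f_j+\lambda(m_1*\dots*m_s)f,\qquad f_j=\lambda(m_{j+1}*\dots*m_s)f .$$
The measure $m_1*\dots*m_s$ has a smooth density, supported in $B_{O(r)}$, whose $C^2$ norm is $O(r^{-d-2})$. So the last term has $L^2$ norm $\ll_Kr^{-d-2}\|(1+\Delta)^{-1}f\|_2$. It remains to treat $w=(1-\lambda(m_j))f_j$.

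In the compact case, let $Q$ be the simple factor with Lie algebra $\mathfrak e_j$, with its Haar measure. In the other case, let $Q=\{e^{tX}e^{yY}:|t|,|y|\le1\}$, with the measure $dt\,dy$. We claim that
$$\int_Q|\langle\lambda(b)v,w\rangle|^2\,db\ll r^{1/2}\|v\|_2^2\,\|f\|_2^2\qquad\text{for all }v\in L^2(G). \tag{8}$$
Granting this, take $v=\lambda(g)f'$ and integrate over $g\in Q^{-1}K'$. By Fubini's theorem, this gives the required bound for $w$ on $K'$.

To prove (8), write $w=w_1+w_2$. Here $w_1$ is the projection of $w$ to the part of the spectrum on which the Casimir operator of $\mathfrak e_j$, respectively $-d\lambda(X)^2$, is at most $1/r$. On that part $1-\lambda(m_j)$ has norm $O(r^{1/2})$. So $\|w_1\|_2\ll r^{1/2}\|f\|_2$, and $w_1$ satisfies (8).

In the compact case, $w_2$ involves only irreducible representations of dimension $\gg r^{-1/2}$. So (8) for $w_2$ follows from the Schur orthogonality relations.

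In the other case, let $E_l$ be the spectral projection of $-i\,d\lambda(X)$ to the interval $[l,l+1)$, for $l\in\mathbb Z$. The function $t\mapsto\langle\lambda(e^{tX})v,w_2\rangle$ is the Fourier transform of a measure whose total variation on $[l,l+1)$ is at most $\|E_lv\|\,\|E_lw_2\|$. Majorizing $\mathbf 1_{[-1,1]}$ by a non-negative function with compactly supported Fourier transform, we obtain
$$\int_{-1}^1|\langle\lambda(e^{tX})v,w_2\rangle|^2dt\ll\sum_l\|E_lv\|^2\|E_lw_2\|^2 .$$
The operator $\lambda(e^{yY})$ dilates the spectrum by $e^{\pm y}$. Hence, for $|l|\ge2$,
$$\int_{-1}^1\|E_l\lambda(e^{yY})v\|^2\,dy\ll\|v\|^2/|l| .$$
Only indices with $|l|\gg r^{-1/2}$ contribute to $w_2$. This proves (8). ∎

*Proof of Theorem 5.* Put $b=1/(4d+8)$ and $\alpha=b/4$, and let $J$ be as in Corollary 18. Choose $0<\varepsilon<1$ with $B_\varepsilon\subseteq U$. Take $k\ge2^{J+4}/b$ large, and let $\mu$ be given by Proposition 13. Write $\Lambda=\lambda(\mu)$. Then $0\le\Lambda\le1$, and $\Lambda$ commutes with $\Delta$.

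Let $\beta$ be a real even Schwartz function with
$$\beta(0)=0,\qquad\operatorname{supp}\widehat\beta\subseteq[-1,1],\qquad\int_0^\infty\beta(t)^2\,\frac{dt}t=1 .$$
Let $f$ be supported in a compact set $K$, with $\|f\|_2\le1$. For $T\ge1$, put $f_T=\beta(\sqrt\Delta/T)f$.

By finite propagation speed for the wave equation [CGT], all the $f_T$ are supported in one compact set. Since $\beta(t)=O(t^2)$, the spectral theorem gives
$$\|f_T\|_2\ll1,\qquad\|\nabla f_T\|_2\ll T,\qquad\|(1+\Delta)^{-1}f_T\|_2\ll T^{-2}.$$

Let $T$ be large, put $\delta=T^{-2}$, and take $n$ as in Corollary 18. We have $\|\lambda(P_\delta)f_T-f_T\|_2\ll_K\delta T$. Apply Lemma 19 with $r=T^{-1/(d+2)}$, together with the Cauchy–Schwarz inequality. This gives
$$\langle\Lambda^nf_T,f_T\rangle\ll_KT^{-1}+\|\mu^{(n)}*P_\delta\|_2\,T^{-b}\ll T^{-b/2}.$$

Our choice of $k$ ensures that $2^n\le T^{b/4}$. Since $t\le\frac12+(2t)^n$ for $0\le t\le1$, it follows that
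$$\langle\Lambda f_T,f_T\rangle\le\tfrac12\|f_T\|_2^2+O_K(T^{-b/4}).$$
Integrate this over $T\ge T_0$ against $dT/T$, and put
$$\Phi(t)=1-\int_{T_0}^\infty\beta(t/T)^2\,\frac{dT}T\in[0,1].$$
We obtain
$$\langle\Lambda f,f\rangle\le\tfrac12\|f\|_2^2+O_K(T_0^{-b/4})+\langle\Phi(\sqrt\Delta)f,f\rangle .$$

The function $\Phi$ tends to $0$ at infinity. By Rellich's theorem, the compression of $\Phi(\sqrt\Delta)$ to $L^2(K)$ is compact. So the last term tends to $0$ along every weakly null sequence. Letting $T_0\to\infty$ completes the proof. ∎

## 7. Proof of Theorem 1

Part (1) is Proposition 20(1).

For part (2), note that an asymptotically invariant sequence on $S$ pulls back to one on $G$. So a gap on $G$ gives a gap on $S$.

Conversely, let $N_0$ be the radical of $G$, and let $N_{j+1}$ be the closure of $[N_j,N_j]$. These are closed normal subgroups, and $N_j=1$ for large $j$. The kernel of $G/N_0\to S$ is central, and the kernel of each map $G/N_{j+1}\to G/N_j$ is abelian. All the groups $G/N_j$ are connected and perfect. Repeated application of Theorem 4 therefore lifts the gap from $S$ to $G$.

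For part (3), we may assume that $G=S$. Suppose that $(f_i)$ is asymptotically invariant and not trivial. By Lemma 6(3), we may pass to a subsequence, subtract a constant and rescale so that $f_i\to0$ and $|f_i|^2dx\to dx$ weakly.

Fix a non-negative $\chi\in C_c(G)$ with $\|\chi\|_2=1$. Choose an identity neighborhood $U$ on which $\langle g\chi,\chi\rangle\ge3/4$, and take $\mu$ from Theorem 5. The sequence $(\chi f_i)$ is weakly null, and $\|\chi f_i\|_2\to1$. For every $\gamma\in\Gamma\cap U$,
$$\langle\gamma(\chi f_i),\chi f_i\rangle=\int(\gamma\chi)\,\chi\,(\gamma f_i)\,\overline{f_i}\longrightarrow\langle\gamma\chi,\chi\rangle\ge\tfrac34 .$$
Averaging over $\mu$ contradicts Theorem 5. ∎

## 8. Proofs of the corollaries

*Proof of Corollary 2.* By [BISG, Theorem D], if $\Gamma\curvearrowright G$ has local spectral gap, then every $\Gamma$-invariant content is a multiple of the Haar measure. For perfect $G$ it thus suffices to exhibit one subgroup $\Gamma$ as in Theorem A.

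The semisimple algebra $\mathfrak g/\mathfrak r$ has a basis with real algebraic structure constants. The elements of $S$ with algebraic entries in this basis form a dense subgroup. Its preimage in $G$ is dense, and contains a countable dense subgroup.

The converse is Proposition 20(2). ∎

*Proof of Corollary 3.* Passing to preimages, we may assume that $G$ is simply connected. Let $P$ be the closed connected normal subgroup with Lie algebra $\mathfrak g^\infty$. It is perfect, and it has the same semisimple quotient as $G$. A sufficiently deep derived subgroup $\Gamma'$ of $\Gamma$ is dense in $P$. By Theorem A, $\Gamma'\curvearrowright P$ has local spectral gap.

Suppose that $\mathfrak g^\infty+\mathfrak h=\mathfrak g$. Then the orbit map $P\to G/H$ is a surjective submersion. The indicator functions of an asymptotically invariant sequence of sets pull back to an asymptotically invariant sequence on $P$, which is trivial. Hence the action is strongly ergodic.

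Now suppose that $\mathfrak g^\infty+\mathfrak h\ne\mathfrak g$. Connected Lie subgroups of the simply connected solvable group $G/P$ are closed. So $Y=G/PH^\circ$ is a manifold of positive dimension.

The countable group $\Gamma\times H/H^\circ$ acts ergodically on $Y$, by left and right translations, through a solvable quotient. By [CFW, Sc], an ergodic action of a countable amenable group on a non-atomic space is not strongly ergodic. Thus there are asymptotically invariant sets $A_i\subseteq Y$ whose indicator functions converge weakly to a constant in $(0,1)$.

A Borel section of $G/H^\circ\to G/H$, followed by the projection to $Y$, gives a map $G/H\to Y$. This map sends $\Gamma$-orbits into orbits, and preimages of null sets are null. The preimages of the $A_i$ show that $\Gamma\curvearrowright G/H$ is not strongly ergodic. ∎

## Appendix A. The case of non-perfect groups

The following obstructions are of a standard kind. We include the arguments because $[G,G]$ need not be closed.

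**Proposition 20.** *Let $G$ be a connected Lie group that is not perfect.*

1. *No countable dense subgroup of $G$ has local spectral gap.*
2. *There is a left-invariant content on $G$ that is not a multiple of the Haar measure.*

*Proof.* Let $\widetilde G\to G$ be the universal cover, with kernel $Z$, and let $\chi:\widetilde G\to\mathbb R$ be a continuous surjective homomorphism. Choose a locally bounded Borel section $s:G\to\widetilde G$ that is smooth near $1$. Let $\tilde g$ be a lift of $g\in G$. As $x$ ranges over a compact set, $s(gx)$ and $\tilde g\,s(x)$ differ by only finitely many elements of $Z$.

(1) Let $\widetilde\Gamma$ be the preimage of $\Gamma$. By Dirichlet's theorem, there are $t_j\to\infty$ with $e^{it_ja}\to1$ for every $a$ in the countable group $\chi(\widetilde\Gamma)$. The functions $u_j=e^{it_j\chi\circ s}$ form an asymptotically invariant sequence. They have modulus one and tend weakly to $0$ near the identity. So the sequence is not trivial.

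(2) There is a rotation-invariant mean on $L^\infty(\mathbb R/\mathbb Z)$ other than the Lebesgue integral [Ru]. By periodization, it gives a translation-invariant positive functional $I$ on the compactly supported functions in $L^\infty(\mathbb R)$, which is not a multiple of the integral.

Let $N=\ker\chi$. For a relatively compact measurable set $A\subseteq\widetilde G$, view $x\mapsto\int_N\mathbf 1_A(xn)\,dn$ as a function on $\widetilde G/N=\mathbb R$. Define $\tilde\nu(A)$ by applying $I$ to this function. Then $\tilde\nu$ is a left-invariant content on $\widetilde G$ that is not a multiple of the Haar measure.

Put $\nu(A)=\tilde\nu(s(A))$. By the finiteness noted above, $\nu$ is a left-invariant content on $G$. Every relatively compact measurable subset of $\widetilde G$ is a finite disjoint union of $Z$-translates of sets $s(A)$. So $\nu$ is not a multiple of the Haar measure either. ∎

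## Appendix B. Products of small commutators

**Lemma 21.** *Let $G$ be a perfect Lie group of dimension $d$, and let $U$ be an identity neighborhood. The products of $d$ commutators of elements of $U$ form an identity neighborhood.*

*Proof.* Choose $X_j,Y_j\in\mathfrak g$, for $1\le j\le d$, such that the brackets $[X_j,Y_j]$ form a basis. For fixed $y$, consider the map
$$(t_1,\dots,t_d)\mapsto\prod_{j=1}^d\bigl[e^{yX_j},e^{t_jY_j}\bigr].$$
It sends $0$ to $1$. Its partial derivatives at $0$ are
$$\mathrm{Ad}(e^{yX_j})Y_j-Y_j=y[X_j,Y_j]+O(y^2),$$
and these form a basis when $y\neq0$ is small. Fix such a $y$ with all $e^{yX_j}\in U$, and apply the inverse function theorem. ∎
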